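\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\def\a{\alpha}
\def\e{\varepsilon}
\def\Om{\varOmega}
\def\RR{\mathbb{R}}
\def\bd{{\partial\varOmega}}

\title{\bf Renormalized potentials on the boundary and the sharp fractional Minkowski inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
We study the renormalized $r^{\a-m}$-potential of a convex body in $\RR^m$ at boundary points, where for $\a=-s\in(-1,0)$ it is a multiple of the fractional mean curvature.
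We prove that, among convex bodies with the same surface area, only balls minimize the total fractional mean curvature, for every $m\ge2$ and every $s\in(0,1)$.
This gives the best constant in an inequality of Cabr\'e, Cozzi and Csat\'o, and shows that round spheres are the only convex minimizers of the fractional Willmore energies.
The proof rests on a nonlocal inequality of Heintze--Karcher type, which holds for a large class of kernels.
\end{abstract}

\section{Introduction}
Let $\Om$ be a convex body in $\RR^m$ $(m\ge2)$ and let $0<s<1$.
The {\em fractional mean curvature} of $\bd$ at $x$ is
\begin{equation}\label{def_Hs}
H_s(x)=\lim_{\e\to+0}\int_{\RR^m\setminus B_\e(x)}\frac{\chi_{\Om^c}(y)-\chi_\Om(y)}{|x-y|^{m+s}}\,d\mu(y).
\end{equation}
It is the first variation of the fractional perimeter (\cite{CRS}).
On a smooth boundary, $(1-s)H_s$ tends to a constant multiple of the mean curvature $H$ as $s$ goes to $1$ (\cite{AV}).

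The classical Minkowski inequality, one of the Aleksandrov--Fenchel inequalities, says that balls minimize $\int_\bd H\,d\sigma$ among convex bodies with a given surface area $A(\bd)$.
Cabr\'e, Cozzi and Csat\'o (\cite{CCC}) obtained a fractional counterpart,
\begin{equation}\label{f_CCC}
\int_\bd H_s\,d\sigma\ge C(m,s)\,A(\bd)^{\frac{m-1-s}{m-1}},
\end{equation}
with a positive constant which is not sharp.
This leaves the problem of finding the best constant and the extremal bodies.
A closely related problem is whether round spheres minimize the {\em fractional Willmore energies} $\int_\bd H_s^{\,p}\,d\sigma$, which were studied for convex hypersurfaces in \cite{BGSS}.
For convex plane curves, the minimality of circles was proved by D\"ohrer and Dohmen (\cite{DD}), and an inequality of this type is a step in the work of Lin, Yang, Yang, Yuan and Zhang (\cite{LYYYZ}).
To our knowledge, when $m\ge3$ both problems have been open for every $s$.

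We solve them in all dimensions.
If $R$ is the radius of a ball with the same surface area as $\Om$, then
\begin{equation}\label{f_main}
\frac1{A(\bd)}\int_\bd H_s\,d\sigma\ \ge\ \frac{2^{1-s}\,\pi^{\frac{m-1}2}\,\varGamma\!\left(\frac{1-s}2\right)}{s\,\varGamma\!\left(\frac{m-s}2\right)}\;R^{-s},
\end{equation}
and equality holds only for balls (Theorem \ref{thm_Minkowski}).
No regularity of $\bd$ is assumed.
Minkowski's inequality is the limit as $s$ goes to $1$.
It follows that only balls minimize the fractional Willmore energy with any exponent $p\ge1$ among convex bodies with a given surface area (Corollary \ref{cor_Willmore}).

The left hand side of \eqref{f_CCC} is the derivative of the fractional perimeter along the parallel bodies of $\Om$.
Hence a Brunn--Minkowski inequality for the fractional perimeter (see \cite{LLS} for such inequalities) bounds it from below by a power of the fractional perimeter.
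Such a bound is weaker than \eqref{f_main}, because balls {\sl maximize} the fractional perimeter when the surface area is fixed (\cite{Pre}).

Our starting point is the work of O'Hara (\cite{O}).
He defined a potential $V^{(\a)}_\Om$ at interior points for every real $\a$ by removing the single divergent term from $\int_\Om|x-y|^{\a-m}d\mu(y)$.
He identified it with an integral of a power of the radial function, and computed it and its derivatives as boundary integrals.
We carry this over to boundary points, where $H_s=-2V^{(-s)}_\Om$.
The divergent term is the same at all regular points of $\bd$, so its integral is a multiple of the area, and it plays no role when the area is fixed.
Thus \eqref{f_main} becomes one of a family of statements on potentials, and we can prove it by working with integrable kernels only.

To be precise, let $\rho_x(v)$ be the length of the chord of $\Om$ which starts from $x\in\bd$ in an inward direction $v$.
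We show that, for any concave nondecreasing function $\varPhi$, balls maximize the integral of $\varPhi\big(\sqrt{\rho_x(v)}\big)$ over all $x$ and $v$ when the area is fixed (Theorem \ref{thm_main}).
This covers $V^{(\a)}_\Om$ for $-1<\a\le\frac12$, and also the curvatures defined by truncated or tempered fractional kernels.

We deform $\Om$ by the inverse mean curvature flow, as Guan and Li (\cite{GL}) did for the classical inequalities.
In the classical case the monotonicity along the flow comes from a pointwise inequality between curvatures.
Here it comes from an inequality between double integrals over $\bd$ (Theorem \ref{thm_HK}), which is the main new ingredient.
We prove it by comparing each chord with the chord in the same direction of the tangent ball that has the same mean curvature, and by adding terms whose integrals are known.
Proving sharp inequalities from pointwise estimates in the length and the two end angles of a chord is an idea found in \cite{BP,Cr,KK}, and such chord integrals are also used in \cite{Pre}.

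\medskip
{\bf Assumption and notation}.

A {\em convex body} is a compact convex set with non-empty interior.
We call it {\em smooth} if its boundary is of class $C^\infty$ and all the principal curvatures are positive.
Their sum is denoted by $H$.
A boundary point $x$ is {\em regular} if it has only one unit outer normal vector $n_x$. Almost every boundary point is regular.
We write $\mu$ for the Lebesgue measure, $\sigma$ for the $(m-1)$-dimensional measure on $\bd$ or on $S^{m-1}$, and $A(\cdot)$ for the total area.

Convergence of convex bodies refers to the Hausdorff distance.
We use the following standard facts (\cite{Sch}).
Smooth convex bodies are dense.
The surface area is strictly increasing with respect to inclusion.
The image of $\sigma$ under the map $\bd\ni x\mapsto(x,n_x)$, which is a support measure of $\Om$, is weakly continuous in $\Om$ (\cite[Section 4.2]{Sch}).

\section{Renormalized potentials on the boundary}
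\subsection{Definition}
Let $x$ be a regular point of $\bd$. Put
\[
S_x=\{v\in S^{m-1}\,|\,v\cdot n_x<0\},\qquad
\rho_x(v)=\max\{u\ge0\,|\,x+uv\in\Om\}.
\]
The radial function $\rho_x$ is positive on the hemisphere $S_x$.
In polar coordinates with center $x$ we have, for $\a\ne0$,
\begin{equation}\label{f_polar}
\int_{\Om\setminus B_\e(x)}|x-y|^{\a-m}\,d\mu(y)
=\frac1\a\int_{S_x}\max\{\rho_x(v),\e\}^\a\,d\sigma(v)-\frac{A(S^{m-1})}{2}\cdot\frac{\e^\a}\a .
\end{equation}
The same formula holds for $\a=0$ if we read $u^\a/\a$ as $\log u$, and we use this convention throughout.
The last term is half of the one that appears at interior points in \cite{O}.

\begin{definition}\label{def_V}
The {\em renormalized $r^{\a-m}$-potential} of $\Om$ at a regular boundary point $x$ is
\[
V^{(\a)}_\Om(x)=\lim_{\e\to+0}\left(\int_{\Om\setminus B_\e(x)}|x-y|^{\a-m}\,d\mu(y)+\frac{A(S^{m-1})}{2}\cdot\frac{\e^\a}\a\right)\in[-\infty,\infty).
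\]
Let $k\ge0$ be a nonincreasing function on $(0,\infty)$ with $\int_1^\infty k(u)u^{m-1}du<\infty$.
We define the {\em nonlocal mean curvature $H_k(x)$ with kernel $k$} by replacing $|x-y|^{-m-s}$ with $k(|x-y|)$ in \eqref{def_Hs}.
\end{definition}

\subsection{Basic properties}
\begin{lemma}\label{lem_radial}
The limits above exist, and
\begin{align}
V^{(\a)}_\Om(x)&=\frac1\a\int_{S_x}\rho_x(v)^\a\,d\sigma(v),\label{f_V_radial}\\
H_k(x)&=2\int_{S_x}\int_{\rho_x(v)}^\infty k(u)\,u^{m-1}\,du\,d\sigma(v).\label{f_H_radial}
\end{align}
In particular, $H_s(x)=-2V^{(-s)}_\Om(x)$.
\end{lemma}
\begin{proof}
The first formula follows from \eqref{f_polar} by monotone convergence.
If $v\in S_x$, the open half line from $x$ in the direction $-v$ lies in $\Om^c$.
So the directions $v$ and $-v$ together contribute $2\int_{\max\{\rho_x(v),\e\}}^\infty k(u)u^{m-1}du$ to the integral over $\RR^m\setminus B_\e(x)$.
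Monotone convergence gives the second formula.
\end{proof}

Up to a constant, the right hand side of \eqref{f_V_radial} is a dual quermassintegral of $\Om$ with respect to a boundary point, as used in \cite{LXYZ}.

\begin{example}\label{ex_ball}
Put $a=-v\cdot n_x$.
The image of the measure $\sigma$ on $S_x$ under $v\mapsto a$ is
\begin{equation}\label{f_density}
A(S^{m-2})\,(1-a^2)^{\frac{m-3}2}\,da\qquad(0<a<1),
\end{equation}
where $A(S^0)=2$.
For a ball of radius $R$ we have $\rho_x(v)=2Ra$.
Hence its potential is finite on the boundary if and only if $\a>-1$, and its fractional mean curvature is $h_{m,s}R^{-s}$, where
\[
h_{m,s}=\frac{2^{1-s}}s\,A(S^{m-2})\int_0^1a^{-s}(1-a^2)^{\frac{m-3}2}da
=\frac{2^{1-s}\,\pi^{\frac{m-1}2}\,\varGamma\!\left(\frac{1-s}2\right)}{s\,\varGamma\!\left(\frac{m-s}2\right)} .
\]
\end{example}

\begin{definition}\label{def_J}
For a concave nondecreasing function $\varPhi:(0,\infty)\to\RR$, put
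\[
J_\varPhi(\Om)=\int_\bd\int_{S_x}\varPhi\Big(\sqrt{\rho_x(v)}\Big)\,d\sigma(v)\,d\sigma(x)\in[-\infty,\infty).
\]
We call $\varPhi$ {\em tame} if it extends to a $C^\infty$ function on $[0,\infty)$ with $\varPhi(0)=0$.
In that case we write
\[
G(r)=\varPhi(\sqrt r),\qquad \gamma(r)=rG'(r),\qquad g(r)=r^{-m}\gamma(r).
\]
\end{definition}

Adding a constant to $\varPhi$ adds a fixed multiple of $A(\bd)$ to $J_\varPhi(\Om)$.
If $\varPhi$ is tame, then $\gamma=\frac12\sqrt r\,\varPhi'(\sqrt r)$ and $r\gamma'=\frac12\gamma+\frac r4\varPhi''(\sqrt r)$.
Therefore $G$, $\gamma$ and $r\gamma'$ are $O(\sqrt r)$ as $r\to+0$, and
\begin{equation}\label{f_gamma}
\gamma\ge0,\qquad \gamma-r\gamma'\ge\tfrac12\gamma .
\end{equation}

\begin{lemma}\label{lem_continuity}
If $\varPhi$ is tame, then
\begin{equation}\label{f_J_potential}
J_\varPhi(\Om)=\int_\bd\int_\Om g(|x-y|)\,d\mu(y)\,d\sigma(x),
\end{equation}
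and $J_\varPhi$ is continuous on the set of convex bodies.
\end{lemma}
\begin{proof}
The formula follows from $G(\rho)=\int_0^\rho g(u)u^{m-1}du$.
Suppose $\Om_j\to\Om$.
Then $\chi_{\Om_j}\to\chi_\Om$ in $L^1$, and the sets $\Om_j$ are uniformly bounded.
Since $g(|\cdot|)$ is locally integrable, the potentials $g(|\cdot|)*\chi_{\Om_j}$ converge to the continuous function $g(|\cdot|)*\chi_\Om$ uniformly on compact sets.
As the surface measures converge weakly, $J_\varPhi(\Om_j)\to J_\varPhi(\Om)$.
\end{proof}

\subsection{Boundary integral expressions and derivatives}
For distinct regular points $x,y\in\bd$ put
\[
r=|x-y|,\qquad v=\frac{y-x}r,\qquad a=-v\cdot n_x,\qquad b=v\cdot n_y .
\]
By convexity $a,b\in[0,1]$.
The vector $n_x+2av$ is the reflection of $n_x$ in the hyperplane orthogonal to the chord.
We measure its distance from $n_y$ by
\begin{equation}\label{def_D}
D=\tfrac12\,|n_y-n_x-2av|^2=1-n_x\cdot n_y-2ab .
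\end{equation}
This quantity vanishes on round spheres. (The angle between the two vectors is a conformal angle, of the kind used for M\"obius energies in \cite{KS}.)
Since $n_x\cdot n_y\ge-1$, we have
\begin{equation}\label{f_D_bound}
0\le D\le2(1-ab).
\end{equation}
Exchanging $x$ and $y$ exchanges $a$ and $b$ and preserves $r$ and $D$.

Define a measure on $\bd\times\bd$ by
\[
d\omega=b\,r^{1-m}\,d\sigma(x)\,d\sigma(y).
\]
For a fixed $x$, the map $y\mapsto v$ is a bijection from $\{y\in\bd\,|\,a>0\}$ onto $S_x$ with Jacobian $b\,r^{1-m}$.
Hence
\begin{equation}\label{f_omega}
r=\rho_x(v)\quad\mbox{and}\quad d\omega=d\sigma(v)\,d\sigma(x)\qquad\mbox{on the set }\{a>0\}.
\end{equation}
If $\Om$ is smooth, this set contains all pairs of distinct points.
In what follows, $\iint$ denotes integration over $\bd\times\bd$, and a function of one variable written without its argument is evaluated at $r$.

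\begin{proposition}\label{prop_derivative}
Let $k$ be a $C^\infty$ function on $[0,\infty)$ which vanishes near $0$, and put
\[
U(x)=\int_\Om k(|x-y|)\,d\mu(y),\qquad I_k(\Om)=\int_\bd U\,d\sigma .
\]
Suppose a smooth convex body moves smoothly with outer normal speed $f$.
\begin{enumerate}
\item We have
\[
\frac{d}{dt}I_k=\int_\bd fHU\,d\sigma+\iint f(x)\,(1-n_x\cdot n_y)\,k\,d\sigma(x)d\sigma(y).
\]
\item If $\displaystyle f=\frac1H-\frac{x\cdot n_x}{m-1}$, then
\[
\frac{d}{dt}I_k=\iint\frac{1-n_x\cdot n_y}{H(x)}\,k\,d\sigma(x)d\sigma(y)-\frac1{m-1}\int r^mk\,d\omega .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The derivative of $I_k$ is $\int_\bd(fHU+f\,n_x\cdot\nabla U+\partial_tU)\,d\sigma$.
We have
\[
\nabla U(x)=-\int_\bd k\,n_y\,d\sigma(y),\qquad \partial_tU(x)=\int_\bd k\,f(y)\,d\sigma(y),
\]
the first formula being the divergence theorem, as in \cite{O}.
It remains to exchange $x$ and $y$ in the term that comes from $\partial_tU$.

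(2) The formula in (1) is linear in $f$.
The speed $1/H$ gives $I_k$ plus the first term of the assertion.
The speed $x\cdot n_x$ is that of the homotheties, and
\[
I_k(\tau\Om)=\tau^{m-1}\int_\bd\int_{S_x}\int_0^{\tau\rho_x(v)}k(u)u^{m-1}\,du\,d\sigma(v)\,d\sigma(x).
\]
By \eqref{f_omega}, the derivative of this at $\tau=1$ is $(m-1)I_k+\int r^mk\,d\omega$.
The two terms $I_k$ cancel.
\end{proof}

For the fractional kernel, (1) also follows from the evolution equation of $H_s$ in \cite{SV}.

\section{The total potential of the boundary}
\subsection{Integral identities for chords}\label{subs_identities}
In this subsection and the next, $\Om$ is a smooth convex body. Put
\begin{equation}\label{def_lambda}
\lambda=\frac{H(x)\,r}{2(m-1)\,a}.
\end{equation}
Then $r/\lambda$ is the length of the chord in the direction $v$ of the ball which is tangent to $\Om$ at $x$ and has mean curvature $H(x)$.
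As the principal curvatures are positive, $a/r$, $b/r$ and $\lambda$ lie between two positive constants, and $D=O(r^2)$.
The measure $\omega$ is finite by \eqref{f_omega}, and all the functions that we integrate against it below are bounded.

\begin{lemma}\label{lem_identities}
Let $F$ be a $C^\infty$ function on $(0,\infty)$ such that $F(u)$ and $uF'(u)$ tend to $0$ as $u\to+0$. Put
\[
N_F(u,a)=(1-a^2)\big(F(u)+uF'(u)\big)-(m-1)\,a^2F(u).
\]
Then
\begin{align}
\int N_F(r,a)\,d\omega&=\int rF'\,D\,d\omega,\label{id_1}\\
\int N_F(r/\lambda,a)\,d\omega&=0,\label{id_2}\\
\int a^2(\lambda-1)\,F\,d\omega&=-\frac1{2(m-1)}\int(F-rF')\,D\,d\omega.\label{id_3}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{def_D} we have $a\,(n_x\cdot n_y)=a(1-D)-2a^2b$.
Exchanging $x$ and $y$ in the first term, we obtain, for any bounded function $\psi$ of $r$,
\begin{equation}\label{f_exchange}
\iint\psi\,a\,(n_x\cdot n_y)\,r^{1-m}\,d\sigma(x)d\sigma(y)=\int\psi\,(1-D-2a^2)\,d\omega .
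\end{equation}

(1) Fix $x$, and regard $r$, $v$ and $a$ as functions of $y\in\RR^m\setminus\{x\}$.
Put $\varphi=rF'$ and
\[
Z=r^{1-m}\varphi\,a\,n_x+r^{1-m}\big(F+(\varphi-mF)a^2\big)\,v .
\]
The first term is $-r^{-m}\varphi\,\big((y-x)\cdot n_x\big)\,n_x$, and its divergence is
\[
-r^{-m}\big(\varphi+(r\varphi'-m\varphi)a^2\big).
\]
Since $a$ is constant on half lines from $x$, the divergence of the second term is $r^{1-m}\partial_r\big(F+(\varphi-mF)a^2\big)$, which is the opposite of the above.
So $\mathrm{div}\,Z=0$.
The flux of $Z$ through $\Om\cap\partial B_\e(x)$ is $O(|F(\e)|+|\varphi(\e)|)$, which tends to $0$.
Hence
\[
\int_\bd\Big(\varphi\,a\,(n_x\cdot n_y)+\big(F+(\varphi-mF)a^2\big)b\Big)\,r^{1-m}\,d\sigma(y)=0 .
\]
Integrating in $x$ and using \eqref{f_exchange}, we get
\[
\int\big(F+\varphi-(mF+\varphi)a^2-\varphi D\big)\,d\omega=0,
\]
which is \eqref{id_1}.

(2) Fix $x$. Then $r/\lambda=\ell a$, where $\ell=2(m-1)/H(x)$ does not depend on $v$. We have
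\[
(1-a^2)^{\frac{m-3}2}N_F(\ell a,a)=\frac{d}{da}\Big((1-a^2)^{\frac{m-1}2}\,a\,F(\ell a)\Big),
\]
and the function which is differentiated vanishes at $a=0$ and $a=1$.
By \eqref{f_density}, the integral of $N_F(\ell a,a)$ over $S_x$ is $0$.
Now \eqref{f_omega} implies \eqref{id_2}.

(3) Fix $y$, put $z=y-x$ and $\psi=r^{-m}F$, and consider the vector field
\[
X(x)=-\psi\,(z\cdot n_y)\,z\qquad(x\in\RR^m\setminus\{y\}).
\]
Its derivative in a direction $w$ is
\[
\psi\,\big((z\cdot n_y)\,w+(w\cdot n_y)\,z\big)+\psi'\,(v\cdot w)(z\cdot n_y)\,z .
\]
Taking the trace over the tangent space of $\bd$ at $x$, we find
\begin{align*}
\mathrm{div}_{\bd}X&=\psi\,\big(m\,rb+ra\,(n_x\cdot n_y)\big)+r^2\psi'\,b\,(1-a^2)\\
&=\Big(F\,a\,(n_x\cdot n_y)+\big(rF'+(mF-rF')a^2\big)b\Big)\,r^{1-m}.
\end{align*}
On the other hand, \eqref{def_lambda} gives
\[
H(x)\,X\cdot n_x=H(x)\,F\,ab\,r^{2-m}=2(m-1)\,\lambda a^2F\;b\,r^{1-m}.
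\]
We apply the tangential divergence theorem on $\bd\setminus B_\e(y)$.
The boundary term is $O(\e^{m-2}\cdot\e^{2-m}|F(\e)|)$, which tends to $0$.
So $\mathrm{div}_\bd X$ and $H\,X\cdot n_x$ have the same integral over $\bd$.
Integrating in $y$ and using \eqref{f_exchange}, we obtain
\begin{align*}
2(m-1)\int\lambda a^2F\,d\omega
&=\int\Big(F\,(1-D-2a^2)+rF'+(mF-rF')a^2\Big)\,d\omega\\
&=\int\Big(N_F(r,a)+2(m-1)a^2F-FD\Big)\,d\omega .
\end{align*}
Together with \eqref{id_1} this is \eqref{id_3}.
\end{proof}

\begin{remark}
Suppose $F(r)=r^\a$ with $\a>0$ and $\a+2\ne m$.
Then the integral of $X$ over $y\in\bd$ is a constant multiple of $\nabla V^{(\a+2)}_\Om$.
Thus \eqref{id_3} is a tangential counterpart of the formula in \cite{O} which expresses $\Delta V^{(\a+2)}_\Om$ in terms of $V^{(\a)}_\Om$.
\end{remark}

\subsection{An inequality of Heintze--Karcher type}
Let $\varPhi$ be tame. Put
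\[
F(r)=\frac1r\int_0^rG(u)\,du,\qquad \varphi=rF',\qquad \beta=\gamma+(m-1)\varphi .
\]
Then
\begin{equation}\label{f_F_relations}
F+\varphi=G,\qquad r\varphi(r)=\int_0^r\gamma(u)\,du,\qquad r\varphi'=\gamma-\varphi .
\end{equation}
Both $F$ and $\beta$ satisfy the assumption of Lemma \ref{lem_identities}.
We add the integrands on the left hand sides of that lemma to $(\lambda^{-1}-1)\gamma$, and define
\begin{equation}\label{def_Q}
Q=(\lambda^{-1}-1)\,\gamma(r)+a^2(\lambda-1)\,\beta(r)+N_F(r,a)-N_F(r/\lambda,a).
\end{equation}
The functions $F$ and $\beta$ have been chosen so that $Q$ vanishes to second order at $\lambda=1$.

\begin{lemma}\label{lem_pointwise}
At every pair of distinct points of $\bd$ we have
\[
Q\ \ge\ \gamma\,\big(1-\lambda^{-\frac12}\big)^2\ \ge\ \gamma\,\frac D2\left(1-\frac1{\lambda ab}\right).
\]
\end{lemma}
\begin{proof}
(1) Since $N_F(u,a)=(1-a^2)G(u)-(m-1)a^2F(u)$, we can write
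\[
Q=(1-a^2)\,Q_1+a^2Q_2+(m-1)\,a^2Q_3,
\]
where
\begin{align*}
Q_1&=G(r)-G(r/\lambda)+(\lambda^{-1}-1)\,\gamma(r),\\
Q_2&=(\lambda+\lambda^{-1}-2)\,\gamma(r),\\
Q_3&=(\lambda-1)\,\varphi(r)-F(r)+F(r/\lambda).
\end{align*}
The concavity of $\varPhi$ implies
\[
G(r)-G(r/\lambda)\ge\varPhi'(\sqrt r)\,\sqrt r\,\big(1-\lambda^{-\frac12}\big)=2\gamma\,\big(1-\lambda^{-\frac12}\big),
\]
and hence $Q_1\ge\gamma\,(1-\lambda^{-1/2})^2$.
Next,
\[
Q_2=\gamma\,\big(1-\lambda^{-\frac12}\big)^2\big(1+\lambda^{\frac12}\big)^2\ge\gamma\,\big(1-\lambda^{-\frac12}\big)^2 .
\]
Finally,
\[
Q_3=\int_{r/\lambda}^r\frac{r\varphi(r)-u\varphi(u)}{u^2}\,du .
\]
By \eqref{f_F_relations} the function $u\varphi(u)$ is nondecreasing, so $Q_3\ge0$ both for $\lambda\ge1$ and for $\lambda<1$.
This proves the first inequality.

(2) The second inequality is clear if $\lambda ab\le1$.
Otherwise \eqref{f_D_bound} and the inequality of arithmetic and geometric means give
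\[
\frac D2\left(1-\frac1{\lambda ab}\right)\le(1-ab)\left(1-\frac1{\lambda ab}\right)
=1+\frac1\lambda-ab-\frac1{\lambda ab}\le\big(1-\lambda^{-\frac12}\big)^2 .
\]
\end{proof}

\begin{theorem}\label{thm_HK}
Let $\Om$ be a smooth convex body in $\RR^m$ and let $\varPhi$ be tame. Then
\begin{equation}\label{f_HK}
(m-1)\iint\frac{1-n_x\cdot n_y}{H(x)}\,g\,d\sigma(x)d\sigma(y)\ \ge\ \int\gamma\,d\omega+\frac1{4(m-1)}\int\gamma D\,d\omega .
\end{equation}
\end{theorem}
\begin{proof}
Let $T$ denote the left hand side. We have
\[
g\,d\sigma(x)d\sigma(y)=\frac{\gamma}{rb}\,d\omega,\qquad
\frac{m-1}{H(x)\,r}=\frac1{2\lambda a},\qquad
1-n_x\cdot n_y=2ab+D .
\]
Therefore
\begin{equation}\label{f_T}
T=\int\gamma\left(\frac1\lambda+\frac D{2\lambda ab}\right)d\omega .
\end{equation}
We integrate \eqref{def_Q}, applying \eqref{id_1} and \eqref{id_2} to $F$, and \eqref{id_3} to $\beta$. This gives
\[
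\int Q\,d\omega=\int(\lambda^{-1}-1)\,\gamma\,d\omega+\int\left(\varphi-\frac{\beta-r\beta'}{2(m-1)}\right)D\,d\omega .
\]
By \eqref{f_F_relations} we have $\beta-r\beta'=\gamma-r\gamma'+(m-1)(2\varphi-\gamma)$, so that
\[
\varphi-\frac{\beta-r\beta'}{2(m-1)}=\frac\gamma2-\frac{\gamma-r\gamma'}{2(m-1)} .
\]
Combining these formulae with \eqref{f_T}, we arrive at the identity
\[
T-\int\gamma\,d\omega=\int\left(Q-\gamma\,\frac D2\Big(1-\frac1{\lambda ab}\Big)\right)d\omega
+\frac1{2(m-1)}\int(\gamma-r\gamma')\,D\,d\omega .
\]
The first integrand on the right is non-negative by Lemma \ref{lem_pointwise}, and the second is at least $\frac12\gamma D$ by \eqref{f_gamma}.
\end{proof}

\begin{remark}
Without its last term, \eqref{f_HK} can be written as
\[
\iint\frac{|n_x-n_y|^2}{H(x)}\,g\,d\sigma d\sigma\ \ge\ \frac1{m-1}\iint(x-y)\cdot(n_x-n_y)\,g\,d\sigma d\sigma .
\]
For the constant kernel $g=1$, which our theorem does not cover, this is the Heintze--Karcher inequality $\int_\bd H^{-1}d\sigma\ge\frac m{m-1}\mu(\Om)$ (\cite{HK,R}).
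\end{remark}

\subsection{Monotonicity along the inverse mean curvature flow}
We need the following result, which is the case of the speed $1/H$ in the theorem of Urbas on expanding convex hypersurfaces (see also \cite{Ge}).

\begin{theorem}[\cite{U}]\label{thm_Urbas}
Let $\Om$ be a smooth convex body in $\RR^m$.
There is a smooth family of smooth convex bodies $\Om_t$ $(0\le t<\infty)$ with $\Om_0=\Om$ whose boundaries move with outer normal speed $1/H$.
The bodies $\widetilde\Om_t=e^{-t/(m-1)}\Om_t$ converge to a ball as $t\to\infty$.
\end{theorem}

When $m=2$ this is elementary, since the support function solves the linear equation $h_t=h_{\theta\theta}+h$.

Note that $\Om\subset\Om_t$ and $A(\partial\Om_t)=e^tA(\bd)$.
Hence $\widetilde\Om_t$ has constant surface area.
It moves with the normal speed in Proposition \ref{prop_derivative} (2).
For any convex body $\Om$ and tame $\varPhi$, put
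\[
\mathcal D_\varPhi(\Om)=\int\gamma D\,d\omega\ge0 .
\]

\begin{proposition}\label{prop_monotone}
Let $\Om$ be a smooth convex body, $B$ a ball with the same surface area, and $\varPhi$ a tame function. Then
\begin{equation}\label{f_deficit}
J_\varPhi(B)-J_\varPhi(\Om)\ \ge\ \frac1{4(m-1)^2}\int_0^\infty\mathcal D_\varPhi(\widetilde\Om_t)\,dt .
\end{equation}
\end{proposition}
\begin{proof}
Take a smooth nondecreasing function $\eta$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$.
We apply Proposition \ref{prop_derivative} (2) to $\widetilde\Om_t$ and $k(r)=\eta(r/\e)\,g(r)$, and integrate over $0\le t\le t_1$.
As $\e$ decreases to $0$, the kernel $k$ increases to $g$, and each term converges by monotone convergence.
By \eqref{f_J_potential} we obtain
\[
J_\varPhi(\widetilde\Om_{t_1})-J_\varPhi(\Om)
=\int_0^{t_1}\left(\iint\frac{1-n_x\cdot n_y}{H(x)}\,g\,d\sigma d\sigma-\frac1{m-1}\int\gamma\,d\omega\right)dt,
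\]
where the inner integrals refer to $\widetilde\Om_t$.
By Theorem \ref{thm_HK} the integrand is at least $\mathcal D_\varPhi(\widetilde\Om_t)/(4(m-1)^2)$.
As $t_1\to\infty$, the body $\widetilde\Om_{t_1}$ converges to a translate of $B$, so Lemma \ref{lem_continuity} gives \eqref{f_deficit}.
\end{proof}

\subsection{Extremeness of balls}
The next lemma allows us to treat the case of equality without any regularity of the boundary.

\begin{lemma}\label{lem_rigidity}
Let $\varPhi(u)=u$. If $\Om_j\to\Om$ are convex bodies and $\mathcal D_\varPhi(\Om_j)\to0$, then $\Om$ is a ball.
\end{lemma}
\begin{proof}
Here $\gamma=\frac12\sqrt r$. Consider the function
\[
\big((x,n),(y,n')\big)\longmapsto\tfrac14\,r^{\frac32-m}\,\max\{v\cdot n',0\}\;\big|n'-n+2(n\cdot v)v\big|^2
\]
on $(\RR^m\times S^{m-1})^2$, extended by $0$ where $x=y$.
It is non-negative and lower semicontinuous.
Its integral against the product of two copies of the image of $\sigma$ under $x\mapsto(x,n_x)$ is $\mathcal D_\varPhi$.
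By the weak continuity of these measures,
\[
\mathcal D_\varPhi(\Om)\le\liminf_{j\to\infty}\mathcal D_\varPhi(\Om_j)=0 .
\]

By \eqref{f_omega}, there is a regular point $x\in\bd$ such that, for almost every $v\in S_x$, the point $y=x+\rho_x(v)v$ is regular and satisfies $n_y=n_x+2av$.
The function $\rho_x$ is locally Lipschitz on $S_x$, because $1/\rho_x$ is the restriction of a convex function on an open half-space, namely the gauge function of $\Om-x$.
Let $\nabla$ denote the gradient on the sphere.
For almost every $v$ the normal $n_y$ is parallel to $v-\nabla\log\rho_x$.
On the other hand, $\nabla a=-(n_x+av)$, and hence
\[
n_x+2av=a\,(v-\nabla\log a).
\]
It follows that $\nabla\log\rho_x=\nabla\log a$ almost everywhere on the connected set $S_x$.
So $\rho_x=2Ra$ for a constant $R>0$, which means that $\Om$ is a ball of radius $R$.
\end{proof}

\begin{theorem}\label{thm_main}
Let $\Om$ be a convex body in $\RR^m$ $(m\ge2)$ and $B$ a ball with the same surface area.
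Let $\varPhi:(0,\infty)\to\RR$ be concave and nondecreasing.
\begin{enumerate}
\item We have $J_\varPhi(\Om)\le J_\varPhi(B)$.
\item If $\varPhi$ is strictly increasing and $J_\varPhi(B)>-\infty$, then equality holds if and only if $\Om$ is a ball.
\end{enumerate}
\end{theorem}
\begin{proof}
Take smooth convex bodies $\Om^j$ which converge to $\Om$.
After homotheties we may assume that they have the same surface area as $\Om$.

(1) If $\varPhi$ is tame, the inequality holds for $\Om^j$ by Proposition \ref{prop_monotone}, and so for $\Om$ by Lemma \ref{lem_continuity}.
In the general case, take a smooth function $\zeta\ge0$ supported in $[1,2]$ with integral $1$, and put
\[
\varPhi_\e(u)=\int_1^2\varPhi(u+\e w)\,\zeta(w)\,dw .
\]
Then $\varPhi_\e-\varPhi_\e(0)$ is tame.
Since $\Om$ and $B$ have the same surface area, the constant $\varPhi_\e(0)$ contributes equally to both sides, and $J_{\varPhi_\e}(\Om)\le J_{\varPhi_\e}(B)$.
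As $\e$ decreases to $0$, the function $\varPhi_\e$ decreases to $\varPhi$, and (1) follows by monotone convergence.

(2) Suppose $J_\varPhi(\Om)=J_\varPhi(B)$.

(i) First assume $\varPhi(u)=u$.
Then $\delta_j=J_\varPhi(B)-J_\varPhi(\Om^j)$ is non-negative and tends to $0$.
Put $\e_j=\sqrt{\delta_j}+1/j$, and let $\Om^j_t$ be the flow of Theorem \ref{thm_Urbas} starting from $\Om^j$.
By \eqref{f_deficit} there is $t_j\in[0,\e_j]$ such that
\[
\mathcal D_\varPhi\big(\widetilde\Om^j_{t_j}\big)\le4(m-1)^2\,\frac{\delta_j}{\e_j}\longrightarrow0 .
\]
The body $\Om^j_{t_j}$ contains $\Om^j$ and has surface area $e^{t_j}A(\bd)$.
Convex bodies which contain a fixed ball and have bounded surface area are uniformly bounded.
So a subsequence of $\Om^j_{t_j}$ converges to a convex body $\Om'$ which contains $\Om$ and has the same surface area.
Hence $\Om'=\Om$.
Since $t_j\to0$, the same subsequence of $\widetilde\Om^j_{t_j}$ converges to $\Om$, and $\Om$ is a ball by Lemma \ref{lem_rigidity}.

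(ii) In the general case, choose $u_0$ so that $u_0^2$ exceeds the diameters of $\Om$ and $B$.
The right derivative $c$ of $\varPhi$ at $u_0$ is positive, and
\[
\varPhi_1(u)=\varPhi(\min\{u,u_0\})-c\min\{u,u_0\}
\]
is concave and nondecreasing.
We have $\varPhi(u)=\varPhi_1(u)+cu$ for $u\le u_0$.
By (1) the inequality holds for both summands, and all the integrals are finite.
So equality holds for the function $u$, and $\Om$ is a ball by (i).
\end{proof}

\begin{corollary}\label{cor_potential}
Let $-1<\a\le\frac12$.
Among convex bodies with the same surface area, balls and only balls maximize $\int_\bd V^{(\a)}_\Om\,d\sigma$.
\end{corollary}
\begin{proof}
By \eqref{f_V_radial} the integral equals $J_\varPhi(\Om)$ with $\varPhi(u)=u^{2\a}/\a$, or with $\varPhi(u)=2\log u$ if $\a=0$.
This function is strictly increasing, and it is concave as $\a\le\frac12$.
The value for a ball is finite by Example \ref{ex_ball}.
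\end{proof}

\subsection{Fractional Minkowski and Willmore inequalities}
\begin{theorem}\label{thm_Minkowski}
Let $m\ge2$ and $0<s<1$. Any convex body $\Om$ in $\RR^m$ satisfies
\begin{equation}\label{f_Minkowski}
\int_\bd H_s\,d\sigma\ \ge\ h_{m,s}\;A(S^{m-1})^{\frac s{m-1}}\,A(\bd)^{\frac{m-1-s}{m-1}},
\end{equation}
where $h_{m,s}$ is given in Example \ref{ex_ball}.
Equality holds if and only if $\Om$ is a ball.
\end{theorem}
\begin{proof}
Since $H_s=-2V^{(-s)}_\Om$, this is Corollary \ref{cor_potential} with $\a=-s$.
The right hand side is the value of the left hand side for a ball with surface area $A(\bd)$.
\end{proof}

\begin{corollary}\label{cor_Willmore}
Let $m\ge2$, $0<s<1$ and $p\ge1$. Any convex body $\Om$ in $\RR^m$ satisfies
\[
\int_\bd H_s^{\,p}\,d\sigma\ \ge\ h_{m,s}^{\,p}\;A(S^{m-1})^{\frac{sp}{m-1}}\,A(\bd)^{1-\frac{sp}{m-1}},
\]
with equality if and only if $\Om$ is a ball.
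In particular, balls are the only minimizers of the scale invariant energy $\int_\bd H_s^{(m-1)/s}\,d\sigma$ among all convex bodies.
\end{corollary}
\begin{proof}
H\"older's inequality gives $\int H_s^{\,p}\,d\sigma\ge A(\bd)^{1-p}\big(\int H_s\,d\sigma\big)^p$, with equality for balls.
Now apply Theorem \ref{thm_Minkowski}.
\end{proof}

\begin{corollary}\label{cor_kernel}
Let $k$ be a kernel as in Definition \ref{def_V} such that $u^{m-\frac12}k(u)$ is nonincreasing.
Then balls minimize $\int_\bd H_k\,d\sigma$ among convex bodies with the same surface area.
\end{corollary}
\begin{proof}
By \eqref{f_H_radial} the integral equals $-2J_\varPhi(\Om)$, where
\[
\varPhi(u)=-\int_{u^2}^\infty k(w)\,w^{m-1}\,dw .
\]
The derivative $\varPhi'(u)=2u^{2m-1}k(u^2)$ is non-negative and nonincreasing, so Theorem \ref{thm_main} applies.
\end{proof}

For example, we can take $k(u)=u^{-m-s}\,\chi_{(0,1)}(u)$ or $k(u)=u^{-m-s}e^{-u}$.

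\begin{remark}
Theorem \ref{thm_Minkowski} does not extend to all bodies with smooth boundary.
Let $\Om=\{\e\le|x|\le1\}$.
Then $H_s=h_{m,s}+O(\e^m)$ on the outer sphere and $H_s=-h_{m,s}\e^{-s}+O(1)$ on the inner one.
So, for small $\e$, the integral of $H_s$ is smaller than that of the unit ball, although the surface area is larger.
See also \cite{JP} for a counterexample to the fractional Michael--Simon inequality, which was proved for convex hypersurfaces in \cite{CCC}.
\end{remark}

We end with two questions which our argument does not answer.

\begin{problem}
(1) Does Corollary \ref{cor_potential} hold for $\frac12<\a<m$?
When $\a=m$ it is the isoperimetric inequality.

(2) Do balls minimize $\int_\bd|H_s|^{(m-1)/s}\,d\sigma$ among all bodies with smooth boundary?
\end{problem}

\end{document}
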